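\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\CC}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\mathrm e}

\begin{document}
\begin{center}
{\LARGE Positivity of Kronecker coefficients:\\[.3pc]
Almost all triples, and all balanced ones}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the Kronecker coefficients $g(\lambda,\mu,\nu)$ of the
symmetric group $S_n$ for large $n$. Pak and Panova (2020) conjectured
that almost all of them are nonzero. We prove this and determine their
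typical size: for almost all triples,
$g(\lambda,\mu,\nu)\sim\e^{6561/1000}f^\lambda f^\mu f^\nu/n!$, where
$f^\lambda$ is the dimension of the representation $\lambda$. The main
step is a deterministic criterion. If $L(\lambda)$ is the length of the
longest row or column of $\lambda$, then $g(\lambda,\mu,\nu)>0$ whenever
$L(\lambda)L(\mu)L(\nu)\le cn^2/\log n$. This is optimal up to the
logarithm. We also obtain an asymptotic formula valid for all triples
of diagrams with rows and columns at most $n^{11/20}$, including
squares and staircases. The proofs rest on a cumulant expansion in a
product ensemble attached to the cells of the diagrams.

\medskip\noindent\emph{2020 MSC}: Primary 20C30; Secondary 05A16,
05A17, 05E10, 60C05
\end{abstract}

\tableofcontents

\section{Introduction}

For a partition $\lambda\vdash n$, let $\chi^\lambda$ be the
corresponding irreducible character of $S_n$, and let $f^\lambda$ be
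its degree. The \emph{Kronecker coefficient}
\begin{equation}\label{eq:g}
g(\lambda,\mu,\nu):=\frac1{n!}\sum_{\sigma\in S_n}
\chi^\lambda(\sigma)\chi^\mu(\sigma)\chi^\nu(\sigma)
\end{equation}
is the multiplicity of $\chi^\nu$ in $\chi^\lambda\chi^\mu$. It is
convenient to divide by the contribution of the identity and to write
\begin{equation}\label{eq:Z}
g(\lambda,\mu,\nu)=\frac{f^\lambda f^\mu f^\nu}{n!}\,Z(\lambda,\mu,\nu).
\end{equation}
We ask when $Z$ is nonzero, and how large it is.

\begin{remark}
No simple answer can cover all triples, because deciding whether
$g(\lambda,\mu,\nu)>0$ is NP-hard \cite{IMW}.
\end{remark}

If $\lambda,\mu,\nu$ are independent with the \emph{Plancherel}
distribution, then orthogonality of characters shows that $Z$ has mean
$1$ and variance tending to $0$ (cf.\ \cite{Sellke1}). However, that
measure is concentrated on a vanishing fraction of all partitions. Pak
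and Panova \cite{PP20} conjectured that $g(\lambda,\mu,\nu)>0$ for
almost all triples in the sense of the \emph{uniform} distribution.

The closest results we know of constrain the factors or enlarge their
number. Work on Saxl's conjecture takes two factors equal to the
staircase \cite{Ikenmeyer}; in particular, Luo and Sellke \cite{LS}
proved that its tensor square contains almost all irreducible
representations. Sellke \cite{Sellke2} showed that a bounded number of
typical factors suffices to produce every irreducible representation.
As for size, Pak, Panova and Yeliussizov \cite{PPY} proved that the
largest coefficient is $\sqrt{n!}\,\e^{-O(\sqrt n)}$. The bounds of
\cite{PP20,PP23} for explicit triples, such as three squares or three
staircases, are far from the predicted order $\sqrt{n!}\,\e^{-O(n)}$.

Our first result proves the conjecture in a quantitative form.

\begin{theorem}\label{th:main1}
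Let $\lambda,\mu,\nu$ be independent uniformly random partitions of $n$.

\textup{(a)} There is a constant $c>0$ such that, for all large $n$,
\[
P\{g(\lambda,\mu,\nu)=0\}\le\exp\{-c\,n^{1/6}(\log n)^{-1/3}\}.
\]

\textup{(b)} As $n\to\infty$, $Z(\lambda,\mu,\nu)\to\e^{6561/1000}$ in
probability.
\end{theorem}

Behind it is a statement about individual triples. Let
$L(\lambda):=\max\{\lambda_1,\lambda'_1\}$, where $\lambda'$ is the
conjugate partition.\footnote{A slightly stronger form of
Theorem~\ref{th:main2} is proved as Theorem~\ref{th:pos}. An asymptotic
formula with relative error $o(1)$ is given in Theorem~\ref{th:asy}.}

\begin{theorem}\label{th:main2}
There are absolute constants $c,C>0$ such that, if
$\lambda,\mu,\nu\vdash n\ge2$ and
\[
L(\lambda)L(\mu)L(\nu)\le\frac{c\,n^2}{\log n},
\]
then $g(\lambda,\mu,\nu)>0$ and
$|\log Z(\lambda,\mu,\nu)|\le C\,L(\lambda)L(\mu)L(\nu)/n$.
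\end{theorem}

In particular, for fixed $K$ and large $n$, every Kronecker coefficient
of three \emph{balanced} diagrams, that is, with $L\le K\sqrt n$, is
positive.

\begin{remark}
There are vanishing coefficients with $L(\lambda)L(\mu)L(\nu)\sim n^2$
(Example~\ref{ex:rect}). The logarithm can be dropped for diagrams with
a bounded number of corners. We do not know whether it can be dropped
in general.
\end{remark}

\begin{remark}
Along the way we prove that
$|\chi^\lambda(\sigma)|\le f^\lambda\,(CL(\lambda)/n)^{|\sigma|}$ for all
$\lambda$ and $\sigma$ (Corollary~\ref{cor:char}). For balanced diagrams
this was conjectured by Moore and Russell \cite{MR}. F\'eray and
\'Sniady \cite{FS} proved it with $\max\{L(\lambda),|\sigma|\}$ in place
of $L(\lambda)$; see also \cite{RS,Teyssier}. Such a bound alone cannot
give Theorem~\ref{th:main2}, since the terms of \eqref{eq:g} may cancel
to exponential accuracy (Example~\ref{ex:cancel}).
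\end{remark}

The plan of the proof resembles that of Bogachev's study of random convex
polygonal lines \cite{Bogachev}, which builds on Sinai \cite{Sinai}. One
replaces an ensemble of fixed size by a product ensemble with a free
parameter, estimates its \emph{cumulants} instead of its moments, and
then restores the size. We do this twice. For the sum \eqref{eq:g}, the
product ensemble consists of anticommuting variables placed in the cells
of the diagrams, and the size is restored by averaging over the free
parameter. For the random partitions themselves, we use the usual
conditioning \cite{Fristedt,Vershik}, as in \cite{Bogachev}.

Several other ideas are not ours. The starting point is the character
formula of Stanley and F\'eray \cite{Feray,FS}, whose unsigned version
is compared with Gaussian matrices in \cite{FS}. Cumulants of characters
of each fixed order are estimated in \cite{Biane,Sniady}. Tree
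expansions for fermions \cite{Lesniewski}, the operator realization of
Section~\ref{sec:op} \cite{OS}, and the use of matrix norms in tree
expansions \cite{Rivasseau} come from constructive field theory. What we
add is a norm estimate that retains the signs in the character formula
and controls the cumulants of all orders at once.

\subsubsection*{Layout.}
Section~\ref{sec2} introduces the product ensemble and expresses $Z$
through its generating function. Moments are estimated in
Section~\ref{sec3} and cumulants in Section~\ref{sec4}. The main
theorems are proved in Section~\ref{sec5}, and Section~\ref{sec6}
contains examples.

\subsubsection*{Some general notation.}
A partition is identified with its set of cells
$\{(p,q):1\le q\le\lambda_p\}$, whose indicator is $\one_\lambda$. The
content of a cell is $q-p$. Note that $L(\lambda)\ge\sqrt n$. We write
$(n)_k:=n(n-1)\cdots(n-k+1)$, and $|\sigma|$ for the least number of
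transpositions with product $\sigma$. For a partition $\rho$, its size
is $|\rho|$, and $z_\rho$ is the order of the centralizer of a
permutation of cycle type $\rho$. All constants are absolute, and
unnumbered constants $c,C>0$ may change from line to line.

For a triple $\lambda^1,\lambda^2,\lambda^3\vdash n$, let $d$ be the
largest number of distinct part sizes in one of them, and put
\begin{equation}\label{eq:eta}
L_\alpha:=L(\lambda^\alpha),\qquad
\eta:=\frac{L_1L_2L_3}{n^2},\qquad
h:=\lceil\log_2(d+1)\rceil.
\end{equation}
Then $\eta\ge n^{-1/2}$, and $1\le h\le C\log n$ for $n\ge2$.

\section{A product ensemble on Young diagrams}\label{sec2}

\subsection{Anticommuting variables and characters}

\subsubsection{The ensemble.}
Fix $\lambda\vdash n$ and let $L=L(\lambda)$. To each cell $x\in\lambda$
attach two generators $\bar\psi_x,\psi_x$ of a real Grassmann algebra;
thus all generators anticommute. Put $\bar\psi_x=\psi_x=0$ for
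$x\notin\lambda$. Define a linear functional by $\langle1\rangle=1$,
\begin{equation}\label{eq:cov}
\langle\bar\psi_x\psi_y\rangle=-\langle\psi_y\bar\psi_x\rangle
=\delta_{xy}\one_\lambda(x),\qquad
\langle\psi_x\psi_y\rangle=\langle\bar\psi_x\bar\psi_y\rangle=0,
\end{equation}
and by \emph{Wick's rule}: for any generators $\phi_1,\dots,\phi_m$,
\begin{equation}\label{eq:wick}
\langle\phi_1\cdots\phi_m\rangle
=\sum_{\Pi}\sgn(\Pi)\prod_{\{i<j\}\in\Pi}\langle\phi_i\phi_j\rangle,
\end{equation}
where $\Pi$ runs over the pairings of $\{1,\dots,m\}$. The right side is
a Pfaffian, so it is alternating and the functional is well defined. In
particular,
\begin{equation}\label{eq:det}
\Bigl\langle\prod_{j=1}^k\bar\psi_{x_j}\psi_{y_j}\Bigr\rangle
=\det\bigl(\delta_{x_iy_j}\one_\lambda(x_i)\bigr)_{i,j=1}^k.
\end{equation}

Form the $L\times L$ matrices $\bar\Psi=(\bar\psi_{pq})$ and
$\Psi=(\psi_{pq})$, and set
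\[
T_i:=\tr\bigl[(\bar\Psi\Psi^{\top})^i\bigr],\qquad
T_\rho:=\prod_jT_{\rho_j}.
\]
These elements are even, so they commute with each other.

\subsubsection{Encoding of characters.}
For $\rho\vdash k\le n$ define the normalized character
\[
\Ch_\rho(\lambda):=(n)_k\,\chi^\lambda(\rho\cup1^{n-k})/f^\lambda .
\]
Let $\pi\in S_k$ have cycle type $\rho$. The Stanley--F\'eray formula
\cite{Feray,FS} states that
\begin{equation}\label{eq:SF}
\Ch_\rho(\lambda)=\sum_{\tau\sigma=\pi}\sgn(\sigma)\,N_\lambda(\sigma,\tau).
\end{equation}
Here $N_\lambda(\sigma,\tau)$ counts the sequences of cells
$(p_j,q_j)\in\lambda$, $j=1,\dots,k$, not necessarily distinct, such
that $q_j$ is constant on the cycles of $\sigma$ and $p_j$ is constant
on the cycles of $\tau$. The order of the factors $\sigma,\tau$ is
immaterial, as one sees by taking inverses.

\begin{lemma}\label{lm:moments}
If $|\rho|\le n$ then $\langle T_\rho\rangle=\Ch_\rho(\lambda)$. If
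$|\rho|>n$ then $T_\rho=0$.
\end{lemma}

\begin{proof}
Grouping the commuting factors along the cycles of $\pi$ shows that
\[
T_\rho=\sum_{p_1,\dots,p_k}\ \sum_{q_1,\dots,q_k}\
\prod_{j=1}^k\bar\psi_{p_jq_j}\psi_{p_{\pi(j)}q_j}.
\]
Apply \eqref{eq:det} and expand the determinant. A permutation $\sigma$
contributes $\sgn(\sigma)$ exactly when
$(p_{\pi(j)},q_j)=(p_{\sigma(j)},q_{\sigma(j)})\in\lambda$ for all $j$.
This means that $q$ is $\sigma$-invariant, $p$ is
$\pi\sigma^{-1}$-invariant, and all $(p_j,q_j)$ lie in $\lambda$. We
obtain \eqref{eq:SF}. If $k>n$, every monomial repeats one of the $n$
generators $\psi_x$ and so vanishes.
\end{proof}

We will use three classical identities (see, e.g., \cite{IO}):
\begin{equation}\label{eq:low}
\begin{gathered}
\Ch_2=2\sum_{(p,q)\in\lambda}(q-p),\qquad
\Ch_3=3\sum_{(p,q)\in\lambda}(q-p)^2-\tfrac32n(n-1),\\
\Ch_{2,2}=\Ch_2^2-4\Ch_3-2n(n-1).
\end{gathered}
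\end{equation}

\subsection{The generating function and its cumulants}

\subsubsection{A free parameter.}
Given $\lambda^1,\lambda^2,\lambda^3\vdash n$, take a separate family of
generators for each diagram. We call these families \emph{species}. They
anticommute with each other, and pairs from different species have
expectation zero. Let $T^\alpha_i$ be the trace $T_i$ of species
$\alpha$, and put $U_i:=T_i^1T_i^2T_i^3$. Define
\begin{equation}\label{eq:W}
W(u):=\Bigl\langle\exp\sum_{i\ge2}\frac{u^i}{i\,n^{2i}}\,U_i\Bigr\rangle
=\sum_{\rho}\frac{u^{|\rho|}}{z_\rho\,n^{2|\rho|}}
\prod_{\alpha=1}^3\Ch_\rho(\lambda^\alpha).
\end{equation}
The last sum is over partitions with $|\rho|\le n$ and no part equal to
$1$, including the empty one. The equality follows from
Lemma~\ref{lm:moments}, since expectations factorize over species. Thus
$W$ is a real polynomial of degree at most $n$, and $W(0)=1$.

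\begin{lemma}\label{lm:gamma}
Let $G_1,G_2$ be independent random variables with density
$t^n\e^{-t}/n!$ on $(0,\infty)$, and let $\zeta:=n^2/(G_1G_2)$. Then
\[
Z(\lambda^1,\lambda^2,\lambda^3)=E\,W(\zeta).
\]
\end{lemma}

\begin{proof}
If $\rho\vdash k$ has no part $1$, the class of type $\rho\cup1^{n-k}$
has $(n)_k/z_\rho$ elements. Hence, by \eqref{eq:g} and \eqref{eq:Z},
\[
Z=\sum_\rho\frac1{z_\rho\,(n)_{|\rho|}^2}
\prod_{\alpha=1}^3\Ch_\rho(\lambda^\alpha).
\]
For $k\le n$ we have $E\,G_1^{-k}=1/(n)_k$, so
$E\,\zeta^k=n^{2k}/(n)_k^2$. Now compare with \eqref{eq:W}.
\end{proof}

\subsubsection{Cumulant expansion.}
The joint cumulants $\varkappa$ of the commuting elements $U_i$ are
defined by the usual relation
\begin{equation}\label{eq:cum}
\langle U_{i_1}\cdots U_{i_r}\rangle
=\sum_{\mathcal P}\prod_{B\in\mathcal P}\varkappa(U_{i_j}:j\in B),
\end{equation}
where $\mathcal P$ runs over the set partitions of $\{1,\dots,r\}$. As
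formal power series in $u$,
\begin{equation}\label{eq:logW}
\log W(u)=\sum_{r\ge1}\frac1{r!}\sum_{i_1,\dots,i_r\ge2}
\frac{\varkappa(U_{i_1},\dots,U_{i_r})}{i_1\cdots i_r}
\Bigl(\frac u{n^2}\Bigr)^{i_1+\dots+i_r}.
\end{equation}
Our aim is to show that this series converges in a disc that contains
almost all the mass of $\zeta$.

\subsection{Auxiliary estimates for matrices}

A finite family of Hilbert space operators $(\mathsf c_x)$ is a
\emph{CAR family} if $\mathsf c_x\mathsf c_y+\mathsf c_y\mathsf c_x=0$
and $\mathsf c_x\mathsf c_y^*+\mathsf c_y^*\mathsf c_x=\delta_{xy}$. In
that case $\|\mathsf c_x\|=1$, and $(\mathsf c_x^*)$ is a CAR family
too. Any CAR family is unitarily equivalent to a direct sum of copies of
the annihilation operators on the exterior algebra (Fock space).

\begin{lemma}\label{lm:CAR}
Let $(\mathsf c_{pq})$ be a CAR family indexed by a set
$S\subset\{1,\dots,L\}^2$, and let $\mathsf c_{pq}=0$ outside $S$. Then
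the operator matrix $M=(\mathsf c_{pq})$ satisfies $\|M\|\le\sqrt{2L}$.
\end{lemma}

\begin{proof}
We may work in Fock space. The matrix for $S$ is the compression of the
matrix for the full square to the subspace where the modes outside $S$
are empty. So assume that $S$ is the full square. Then $MM^*=L-J$, where
\[
J=\sum_{p,p'}e_{pp'}\otimes\sum_q\mathsf c^*_{p'q}\mathsf c_{pq}
\]
and $e_{pp'}$ are matrix units. On
$\bigwedge^m(\CC^L\otimes\CC^L)\subset(\CC^L\otimes\CC^L)^{\otimes m}$,
the inner sum acts as $e_{p'p}\otimes1$ summed over the $m$ tensor
factors.

Label the auxiliary space $\CC^L$ by $0$, and the $m$ copies of $\CC^L$
carrying the row index by $1,\dots,m$. Then $J$ is a restriction of the
sum of transpositions $(0\,1)+\dots+(0\,m)$ acting on these $m+1$
spaces. This is a Jucys--Murphy element, so its eigenvalues are contents
of cells of the diagrams occurring in $(\CC^L)^{\otimes(m+1)}$
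\cite{OV}. By Schur--Weyl duality those diagrams have at most $L$ rows.
Hence $J\ge1-L$ and $MM^*\le2L-1$.
\end{proof}

The next lemma is the standard dyadic decomposition of a triangular
matrix (cf.\ \cite{KP}).

\begin{lemma}\label{lm:mask}
Suppose that $\lambda$ has at most $2^h-1$ distinct part sizes. Then
$h^{-1}\one_\lambda(p,q)$ is a convex combination of functions
$v(p)w(q)$ with $|v|,|w|\le1$.
\end{lemma}

\begin{proof}
Let $t(p)$ be the number of distinct part sizes not exceeding
$\lambda_p$, and $s(q)$ the number of those less than $q$. Then
$(p,q)\in\lambda$ if and only if $s(q)<t(p)$. Write both numbers with
$h$ binary digits. The inequality holds exactly when there is a place
$j$ where $s(q)$ has digit $0$, $t(p)$ has digit $1$, and all earlier
digits agree. Such a place is unique.

Give each binary string an independent uniform random sign. Let $v_j(p)$
be the sign of the first $j-1$ digits of $t(p)$ if its $j$-th digit is
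$1$, and zero otherwise. Let $w_j(q)$ be the sign of the first $j-1$
digits of $s(q)$ if its $j$-th digit is $0$, and zero otherwise. Then
$\one_\lambda(p,q)=\sum_{j=1}^hE\,v_j(p)w_j(q)$.
\end{proof}

\section{Estimates of moments}\label{sec3}

\subsection{Correlated copies and their operator realization}\label{sec:op}

Take $r$ copies $\bar\psi^{(j)}_x,\psi^{(j)}_x$ of all the generators,
where $x$ now ranges over the disjoint union of the three diagrams.
Given a real symmetric $r\times r$ matrix $X$ with unit diagonal, define
$\langle\cdot\rangle_X$ by Wick's rule and \eqref{eq:cov}, modified to
\[
\langle\bar\psi_x^{(j)}\psi_y^{(k)}\rangle_X=X_{jk}\,\delta_{xy}.
\]

\begin{lemma}\label{lm:op}
If $X$ is positive semidefinite, the generators can be represented by
anticommuting operators of norm at most $2$ so that
$\langle\cdot\rangle_X$ is the expectation in a unit vector. Moreover,
the matrices $\bar\Psi^{(j)}$ and $\Psi^{(j)\top}$ of species $\alpha$
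have norm at most $2\sqrt{2L_\alpha}$.
\end{lemma}

\begin{proof}
Write $X_{jk}=(\xi_j,\xi_k)$ with real unit vectors $\xi_j$. In a Fock
space, let $\mathsf a_x^{(j)}$ and $\mathsf b_x^{(j)}$ be the
annihilation operators of the vectors $e_x\otimes\xi_j\otimes e_1$ and
$e_x\otimes\xi_j\otimes e_2$, where $(e_x)$ and $(e_1,e_2)$ are
orthonormal systems. Put
\[
\bar\psi_x^{(j)}=\mathsf a_x^{(j)}+\mathsf b_x^{(j)*},\qquad
\psi_x^{(j)}=\mathsf a_x^{(j)*}-\mathsf b_x^{(j)}.
\]
The anticommutator of $\bar\psi_x^{(j)}$ and $\psi_y^{(k)}$ is
$X_{jk}\delta_{xy}-X_{jk}\delta_{xy}=0$, and the other anticommutators
vanish term by term. Vacuum expectations obey Wick's rule and have the
required values on pairs. For fixed $j$, each of the two matrices is a
sum or difference of two matrices covered by Lemma~\ref{lm:CAR}.
\end{proof}

\subsection{Products of traces}

A \emph{loop} of species $\alpha$ and order $m\ge1$ is an expression
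\[
\tr(M_1D_1M_2D_2\cdots M_{2m}D_{2m}).
\]
Here $M_i$ is some copy of $\bar\Psi$ for odd $i$, and some copy of
$\Psi^\top$ for even $i$, all of species $\alpha$. The $D_i$ are
diagonal matrices with entries in $[-1,1]$. For instance, $T_m^\alpha$
is a loop of order $m$.

\begin{lemma}\label{lm:loop}
If $X$ is positive semidefinite and $H_1,\dots,H_N$ are loops of species
$\alpha_i$ and orders $m_i$, then
\[
|\langle H_1\cdots H_N\rangle_X|\le\prod_{i=1}^N4n\,(8L_{\alpha_i})^{m_i-1}.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lm:op} it suffices to bound the operator norm of one loop.
Put $B=D_1M_2\cdots M_{2m-1}D_{2m-1}$ and $M'=M_{2m}D_{2m}$. The loop
equals
\[
\sum_{p,q,q'}(M_1)_{pq}\,B_{qq'}\,M'_{q'p}.
\]
This is the product of a row indexed by $(p,q)$, the matrix
$I\otimes B$, and a column indexed by $(p,q')$. The row and the column
each have at most $n$ nonzero entries, of norm at most $2$. Their norms
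are therefore at most $2\sqrt n$. Finally,
$\|B\|\le(2\sqrt{2L_\alpha})^{2m-2}=(8L_\alpha)^{m-1}$.
\end{proof}

\begin{corollary}\label{cor:char}
For all $\lambda\vdash n$ and $\sigma\in S_n$,
\[
|\chi^\lambda(\sigma)|\le f^\lambda\bigl(32\,\e^2L(\lambda)/n\bigr)^{|\sigma|}.
\]
\end{corollary}

\begin{proof}
Let $\rho\vdash k$ list the nontrivial cycles of $\sigma$. By Lemmas
\ref{lm:moments} and \ref{lm:loop},
\begin{equation}\label{eq:Chbound}
|\Ch_\rho(\lambda)|\le\prod_j4n\,(8L)^{\rho_j-1}.
\end{equation}
Divide by $(n)_k\ge(n/\e)^k$. A cycle of length $i\ge2$ then contributes
at most $4\e\,(8\e L/n)^{i-1}\le(32\,\e^2L/n)^{i-1}$.
\end{proof}

\section{Estimates of cumulants}\label{sec4}

\subsection{The tree formula}

We recall the forest formula of Brydges--Kennedy and
Abdesselam--Rivasseau \cite{BK,AR}. Let $\Phi$ be a polynomial in the
variables $X_{jk}=X_{kj}$, $1\le j<k\le r$. For a forest $\mathcal F$ on
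$\{1,\dots,r\}$ with edge weights $w\in[0,1]^{\mathcal F}$, let
$X^{\mathcal F,w}_{jk}$ be the least weight on the path from $j$ to $k$,
or $0$ if there is no path. Put $X^{\mathcal F,w}_{jj}=1$. Then
$X^{\mathcal F,w}$ is positive semidefinite, and
\begin{equation}\label{eq:BKAR}
\Phi\big|_{X_{jk}\equiv1}=\sum_{\mathcal F}\int_{[0,1]^{\mathcal F}}
(\partial_{\mathcal F}\Phi)(X^{\mathcal F,w})\,\mathrm dw,\qquad
\partial_{\mathcal F}:=\prod_{jk\in\mathcal F}\frac\partial{\partial X_{jk}}.
\end{equation}

Apply this to
\[
\Phi(X):=\bigl\langle U^{(1)}_{i_1}\cdots U^{(r)}_{i_r}\bigr\rangle_X,
\]
where $U_i^{(j)}$ is built from the $j$-th copy of the generators. By
Wick's rule, the left side of \eqref{eq:BKAR} is
$\langle U_{i_1}\cdots U_{i_r}\rangle$. Each term on the right
factorizes over the components of $\mathcal F$, because the entries of
$X^{\mathcal F,w}$ between components vanish and the $U_i^{(j)}$ are
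even. Comparison with \eqref{eq:cum}, by induction on $r$, gives
\begin{equation}\label{eq:tree}
\varkappa(U_{i_1},\dots,U_{i_r})=\sum_{\mathcal T}\int_{[0,1]^{\mathcal T}}
(\partial_{\mathcal T}\Phi)(X^{\mathcal T,w})\,\mathrm dw,
\end{equation}
where $\mathcal T$ runs over the spanning trees on $\{1,\dots,r\}$.

\subsection{A bound for all orders}

\begin{theorem}\label{th:cum}
For $r\ge1$, $i_1,\dots,i_r\ge2$ and $s:=i_1+\dots+i_r$,
\[
|\varkappa(U_{i_1},\dots,U_{i_r})|\le
i_1\cdots i_r\;s^{r-2}\,(6h)^{r-1}\,(4n)^{2r+1}\,(512\,L_1L_2L_3)^{s-r}.
\]
\end{theorem}

\begin{proof}
Fix a spanning tree $\mathcal T$ and a positive semidefinite $X$ with
unit diagonal.

\emph{Step 1.} The product $U^{(1)}_{i_1}\cdots U^{(r)}_{i_r}$ consists
of $3r$ loops. Expanding the traces gives a sum, over matrix indices, of
words in the generators. All these words have the same pattern of
positions, each position being one occurrence of a matrix $\bar\Psi$ or
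$\Psi^\top$. In Wick's rule a pairing carries one factor $X_{jk}$ for
each pair joining copies $j$ and $k$.

Consequently, $\partial_{\mathcal T}\Phi$ is a sum over
\emph{selections}. A selection assigns to each edge $jk\in\mathcal T$ a
position in copy $j$ and a position in copy $k$. The two positions are
of the same species, one is of type $\bar\Psi$ and the other of type
$\Psi^\top$, and all selected positions are distinct. There are at most
$\prod_{jk\in\mathcal T}6\,i_ji_k$ selections.

The term of a selection is obtained by deleting each selected pair of
generators $\bar\psi_x,\psi_y$, inserting the factor
$\delta_{xy}\one_\lambda(x)$ for the relevant diagram $\lambda$, and
applying $\langle\cdot\rangle_X$ to the remaining word. There is also an
overall sign, which depends on the positions but not on the matrix
indices. Since the generators anticommute, any fixed rearrangement of
positions likewise changes only the overall sign.

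\emph{Step 2.} Fix a selection and delete its pairs one at a time. As
$\mathcal T$ has no cycles, the two positions of the next pair always
lie in different loops, say of orders $m$ and $m'$. Rotate these loops
into the form $\tr(\bar\Psi B)$ and $\tr(\Psi^\top B')$, with the
selected positions in front. Up to sign, the deletion replaces their
product by
\[
\sum_{p,q}\one_\lambda(p,q)\,B_{qp}\,B'_{pq}.
\]
By Lemma~\ref{lm:mask}, this is $h$ times a convex combination of
expressions
\[
\sum_{p,q}v(p)w(q)B_{qp}B'_{pq}=\tr(D_wBD_vB'),
\]
where $D_v,D_w$ are diagonal with entries $v(p),w(q)$. Apart from
diagonal factors, $B$ begins and ends with a matrix of type $\Psi^\top$,
and $B'$ begins and ends with one of type $\bar\Psi$. So the last trace
is, up to sign, a loop of order $m+m'-1$.

\emph{Step 3.} Each deletion lowers the number of loops by one. For each
species it preserves the sum of $m-1$ over the loops of that species,
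which initially equals $s-r$. After $r-1$ deletions there remain $2r+1$
loops. By Lemma~\ref{lm:loop}, the term of the selection is at most
\[
h^{r-1}(4n)^{2r+1}\prod_{\alpha=1}^3(8L_\alpha)^{s-r}
\]
in absolute value. Substitute this into \eqref{eq:tree} and use the
weighted Cayley formula
$\sum_{\mathcal T}\prod_{jk\in\mathcal T}i_ji_k=i_1\cdots i_r\,s^{r-2}$.
\end{proof}

\subsection{A disc free of zeros}

Put $R:=30$, so that $\e^2/R<1/4$. For $\ell\ge1$, let $F_\ell(u)$ be
the sum of those terms of \eqref{eq:logW} for which
$\sum_j(i_j-1)=\ell$. In particular,
\begin{equation}\label{eq:F12}
F_1(u)=\frac{\langle U_2\rangle}{2n^4}\,u^2,\qquad
F_2(u)=\frac{\langle U_3\rangle}{3n^6}\,u^3
+\frac{\varkappa(U_2,U_2)}{8n^8}\,u^4.
\end{equation}

\begin{lemma}\label{lm:disc}
There is an absolute constant $C_1\ge1$ such that
\begin{equation}\label{eq:Fl}
|F_\ell(u)|\le n\,h^{\ell-1}(C_1\eta)^\ell\qquad(|u|\le R,\ \ell\ge1).
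\end{equation}
If $h\eta\le\varepsilon_0:=1/(8C_1)$, then $W=\e^F$ on the disc
$|u|\le R$, where $F:=\sum_{\ell\ge1}F_\ell$ is real on the real axis
and $|F|\le2C_1n\eta\le n/4$.
\end{lemma}

\begin{proof}
There are $2^{\ell-1}$ tuples $(i_1,\dots,i_r)$ contributing to
$F_\ell$. Each has $r\le\ell$ and $s=\ell+r\le2\ell$. By
Theorem~\ref{th:cum} and the inequality $s^{r-2}/r!\le\e^s$, its term is
at most
\[
4n\,(\e R)^s\,(6h)^{r-1}\,16^r\,(512\,\eta)^\ell .
\]
This proves \eqref{eq:Fl}. If $h\eta\le\varepsilon_0$, the series
\eqref{eq:logW} therefore converges absolutely on the disc. The formal
identity $W=\e^F$ then holds there as an identity of functions.
\end{proof}

\section{Positivity and asymptotics}\label{sec5}

\subsection{The positivity criterion}

Since $h\le C\log n$, the following result implies
Theorem~\ref{th:main2}.

\begin{theorem}\label{th:pos}
There is an absolute constant $\varepsilon\in(0,\varepsilon_0]$ such
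that, if $h\eta\le\varepsilon$, then $Z>0$ and $|\log Z|\le Cn\eta$.
Moreover,
\begin{equation}\label{eq:restore}
Z=\bigl(1+O(\e^{-n/2})\bigr)\,E\bigl[\e^{F(\zeta)};\,\zeta\le R\bigr].
\end{equation}
\end{theorem}

\begin{proof}
Because $\eta\ge n^{-1/2}$, the hypothesis forces
$n\ge\varepsilon^{-2}$, so we may assume that $n$ is large. We have
\[
P\{\zeta>R\}\le E(\zeta/R)^n=R^{-n}(n^n/n!)^2\le4^{-n}.
\]
By Lemma~\ref{lm:disc} and Cauchy's inequality, the coefficient of $u^k$
in $W$ is at most $\e^{n/4}R^{-k}$ in absolute value. Since
$\deg W\le n$, it follows that
\[
E\bigl[|W(\zeta)|;\,\zeta>R\bigr]\le(n+1)\,\e^{n/4}\,E(\zeta/R)^n=O(\e^{-n}).
\]
On the event $\zeta\le R$ we have $W(\zeta)=\e^{F(\zeta)}$ with
$F(\zeta)$ real. Hence
\[
\tfrac12\e^{-n/4}\le\tfrac12\e^{-2C_1n\eta}\le
E\bigl[W(\zeta);\,\zeta\le R\bigr]\le\e^{2C_1n\eta}.
\]
Lemma~\ref{lm:gamma} now gives \eqref{eq:restore}. The other assertions
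follow, as $n\eta\ge1$.
\end{proof}

\subsection{An asymptotic formula}

Define two statistics of a diagram, both explicit by \eqref{eq:low}:
\[
a(\lambda):=n^{-3/2}\Ch_2(\lambda),\qquad
b(\lambda):=n^{-2}\Ch_3(\lambda).
\]
We write $a_\alpha=a(\lambda^\alpha)$ and $b_\alpha=b(\lambda^\alpha)$.

\begin{theorem}\label{th:asy}
As $n\to\infty$, uniformly over triples with $L_1,L_2,L_3\le n^{11/20}$,
\begin{equation}\label{eq:asy}
\begin{split}
\log Z={}&\tfrac12\sqrt n\,a_1a_2a_3+\tfrac13b_1b_2b_3+(a_1a_2a_3)^2\\
&-\tfrac14\sum_{\alpha=1}^3(2b_\alpha+1)\prod_{\beta\ne\alpha}a_\beta^2+o(1).
\end{split}
\end{equation}
\end{theorem}

\begin{proof}
Here $\eta\le n^{-0.35}$, so Theorem~\ref{th:pos} applies for large $n$.

\emph{Step 1: the value $F(1)$.} By \eqref{eq:F12}, $F_1(u)=Au^2$ with
$A=\frac12\sqrt n\,a_1a_2a_3$. By \eqref{eq:Fl}, we have $A=O(n\eta)$
and, on the disc,
\begin{equation}\label{eq:rem}
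F-F_1=O(nh\eta^2),\qquad F-F_1-F_2=O(nh^2\eta^3)=o(1).
\end{equation}
Next,
$\varkappa(U_2,U_2)=\prod_\alpha\Ch_{2,2}(\lambda^\alpha)
-\prod_\alpha\Ch_2(\lambda^\alpha)^2$, so \eqref{eq:low} gives
\[
F_2(1)=\tfrac13b_1b_2b_3+\frac n8\Bigl[\prod_{\alpha=1}^3
\Bigl(a_\alpha^2-\frac{4b_\alpha+2-2/n}{n}\Bigr)
-\prod_{\alpha=1}^3a_\alpha^2\Bigr].
\]
By \eqref{eq:Chbound}, $a_\alpha=O(n^{0.05})$ and $b_\alpha=O(n^{0.1})$.
Expanding the product, we get
\begin{equation}\label{eq:F1}
F(1)=A+\tfrac13b_1b_2b_3
-\tfrac14\sum_{\alpha=1}^3(2b_\alpha+1)\prod_{\beta\ne\alpha}a_\beta^2+o(1).
\end{equation}

\emph{Step 2: large deviations of $\zeta$.} Write $G_1=n\e^x$ and
$G_2=n\e^y$, so that $\zeta=\e^{-x-y}$. By Stirling's formula, the
density of $(x,y)$ is
\[
(1+o(1))\,\frac n{2\pi}\exp\{x+y-n\varphi(x)-n\varphi(y)\},\qquad
\varphi(x):=\e^x-1-x.
\]
Put $t:=|x|+|y|$ and $t_0:=n^{-0.34}$. We have
$\varphi(x)+\varphi(y)\ge c\min\{t^2,t\}$. For $\zeta\le R$ we also have
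\[
|F(\zeta)-F(1)|\le Cn\eta\min\{1,t\}.
\]
For $t\le1$ this follows from Cauchy's estimate of $F'$, and for $t>1$
from the bound on $|F|$. Since $\eta=o(t_0)$, on the region $t>t_0$ the
integrand in \eqref{eq:restore} is at most
$Cn\exp(F(1)-cn\min\{t^2,t\})$. As $nt_0^2=n^{0.32}$, this region
contributes $o(\e^{F(1)})$.

\emph{Step 3: the Gaussian window.} Let $t\le t_0$. The density is then
$(1+o(1))\frac n{2\pi}\e^{-n(x^2+y^2)/2}$, because $nt_0^3\to0$. By
\eqref{eq:rem} and Cauchy's estimate,
\[
F(\zeta)-F(1)=-2A(x+y)+O(n\eta t_0^2+nh\eta^2t_0)=-2A(x+y)+o(1).
\]
The resulting Gaussian integrand has width $n^{-1/2}=o(t_0)$ and is
centred at $x=y=-2A/n=o(t_0)$. So the window contributes
$(1+o(1))\exp\{F(1)+4A^2/n\}$. Since $4A^2/n=(a_1a_2a_3)^2\ge0$, this
dominates the contribution of Step~2. Together with \eqref{eq:restore}
and \eqref{eq:F1}, it proves \eqref{eq:asy}.
\end{proof}

\subsection{Uniformly random partitions}

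Let $P_n$ be the uniform measure on the $p(n)$ partitions of $n$, and
put $\theta:=\pi/\sqrt{6n}$. The following estimates are of a standard
kind (cf.\ \cite{Fristedt,Vershik}); we include the proof.

\begin{lemma}\label{lm:random}
For $t\ge1$,
\begin{equation}\label{eq:tail}
P_n\{L(\lambda)>t\}\le Cn^{3/2}\e^{-\theta t}.
\end{equation}
With $P_n$-probability tending to $1$,
\[
L(\lambda)\le\sqrt n\log^2n,\qquad
a(\lambda)=O(n^{-1/4}\log^6n),\qquad
b(\lambda)=\tfrac{27}{10}+o(1).
\]
\end{lemma}

\begin{proof}
Let $\mathcal X=\{\frac12,\frac32,\dots\}$. Encode $\lambda$ by the two
subsets of $\mathcal X$ formed by the numbers $\lambda_p-p+\frac12$ and
by the numbers $\lambda'_p-p+\frac12$, where $(p,p)\in\lambda$. Denote
their indicators by $\omega^+$ and $\omega^-$. This identifies the
partitions of $n$ with the set
\[
\mathcal E_n:=\Bigl\{\sum_x(\omega_x^+-\omega_x^-)=0,\ \
\sum_xx\,(\omega_x^++\omega_x^-)=n\Bigr\}.
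\]
Let $Q$ make all the $\omega_x^\pm$ independent, with
$Q\{\omega^\pm_x=1\}=1/(1+\e^{\theta x})$. All points of $\mathcal E_n$
have the same probability, so $P_n=Q(\,\cdot\mid\mathcal E_n)$ and
\[
Q(\mathcal E_n)=p(n)\,\e^{-\theta n}\prod_{x\in\mathcal X}(1+\e^{-\theta x})^{-2}.
\]
Comparison with an integral gives
$2\sum_x\log(1+\e^{-\theta x})=\pi^2/(6\theta)+O(1)=\theta n+O(1)$. The
Hardy--Ramanujan formula gives $p(n)\ge c\,n^{-1}\e^{2\theta n}$. Hence
\begin{equation}\label{eq:local}
Q(\mathcal E_n)\ge c/n .
\end{equation}

If $L(\lambda)>t$, then $\omega_x^+=1$ or $\omega_x^-=1$ for some
$x>t-\frac12$. This event has $Q$-probability at most
$C\theta^{-1}\e^{-\theta t}$, and \eqref{eq:tail} follows from
\eqref{eq:local}.

Summing the contents in \eqref{eq:low} over the diagonal hooks, we get,
on $\mathcal E_n$,
\[
\Ch_2=\sum_xx^2(\omega_x^+-\omega_x^-),\qquad
\Ch_3=\sum_xx^3(\omega_x^++\omega_x^-)-\tfrac n4-\tfrac32n(n-1).
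\]
Take $t=\sqrt n\log^2n$. By \eqref{eq:tail} we may restrict both sums to
$x\le t$. Under $Q$, the first restricted sum has mean zero, and the
second has mean
\[
(2+o(1))\int_0^\infty\frac{x^3\,\mathrm dx}{1+\e^{\theta x}}
=(1+o(1))\frac{7\pi^4}{60\,\theta^4}=\bigl(\tfrac{21}5+o(1)\bigr)n^2 .
\]
By Hoeffding's inequality, the two sums lie within $t^{5/2}\log n$ and
$t^{7/2}\log n$ of their respective means, except with $Q$-probability
$O(\e^{-c\log^2n})$. By \eqref{eq:local}, the exceptional probability
still tends to zero after conditioning. It remains to note that
$\frac{21}5-\frac32=\frac{27}{10}$.
\end{proof}

\subsection{Proof of Theorem \ref{th:main1}}

(a) If $g(\lambda,\mu,\nu)=0$, then by Theorem~\ref{th:main2} one of the
three diagrams has $L>(cn^2/\log n)^{1/3}$. Apply \eqref{eq:tail} with
this value of $t$.

(b) By Lemma~\ref{lm:random}, Theorem~\ref{th:asy} applies with
probability tending to $1$. Moreover,
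$\sqrt n\,a_1a_2a_3=O(n^{-1/4}\log^{18}n)$, and the other terms of
\eqref{eq:asy} that contain some $a_\alpha$ also tend to zero. Therefore
$\log Z\to\frac13\bigl(\frac{27}{10}\bigr)^3=\frac{6561}{1000}$ in
probability.\hfill$\square$

\section{Examples}\label{sec6}

\begin{example}
Let $\delta_k$ be the $k\times k$ square and let $\rho_k=(k,k-1,\dots,1)$
be the staircase. Both are self-conjugate, so $a=0$. The sum of squared
contents is asymptotic to $n^2/6$ for the square and to $n^2/3$ for the
staircase, where $n$ is the size of the diagram. By \eqref{eq:low},
$b(\delta_k)\to-1$ and $b(\rho_k)\to-\frac12$. Theorem~\ref{th:asy}
gives
\[
g(\delta_k,\delta_k,\delta_k)\sim\e^{-1/3}\,\frac{(f^{\delta_k})^3}{n!},\qquad
g(\rho_k,\rho_k,\rho_k)\sim\e^{-1/24}\,\frac{(f^{\rho_k})^3}{n!}.
\]
By the hook length formula both are $\sqrt{n!}\,\e^{-O(n)}$, the order
of growth predicted by Pak and Panova.
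\end{example}

\begin{example}\label{ex:cancel}
Conjugation changes the sign of $a$ and preserves $b$ and $f^\lambda$.
Hence, in the range of Theorem~\ref{th:asy},
\[
\frac{g(\lambda,\mu,\nu)}{g(\lambda,\mu,\nu')}\sim
\exp\bigl\{\sqrt n\,a(\lambda)a(\mu)a(\nu)\bigr\}.
\]
If $\lambda$ has $2k$ rows of length $k$, then $a(\lambda)=-1/\sqrt2$.
So $Z(\lambda,\lambda,\lambda)$ is exponentially small in $\sqrt n$,
although it is a sum in which the identity contributes $1$.
\end{example}

\begin{example}
Suppose that $L(\lambda),L(\mu)\le K\sqrt n$. By Theorem~\ref{th:main2},
the product $\chi^\lambda\chi^\mu$ contains every $\chi^\nu$ with
$L(\nu)\le cn/(K^2\log n)$. By \eqref{eq:tail}, for fixed $K$ it misses
at most a fraction $\exp\{-c\sqrt n/(K^2\log n)\}$ of the irreducible
characters when $n$ is large. Thus the conclusion of \cite{LS} for the
staircase holds for any two balanced diagrams.
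\end{example}

\begin{example}\label{ex:rect}
Let $\lambda$ have $m$ rows of length $k\le m$. Then
$g(\lambda,\lambda,\lambda)$ is the dimension of the space of
$SL_m^3$-invariant polynomials of degree $mk$ on $(\CC^m)^{\otimes3}$,
studied in \cite{BI}. It is known to vanish for $k<\sqrt m$. Here $h=1$
and $\eta=m/k^2$, so Theorem~\ref{th:pos} shows that it is positive for
all $k$ with $\sqrt{m/\varepsilon}\le k\le m$. On the other hand,
$m=k^2+1$ gives a vanishing coefficient with $\eta=1+k^{-2}$. Hence the
order $n^2$ in the positivity criterion cannot be increased.
\end{example}

\end{document}
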